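\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\wh}{\widehat}
\newcommand{\e}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\p}{\partial}
\newcommand{\id}{\mathbf{1}}
\newcommand{\sgrad}{\operatorname{sgrad}}
\newcommand{\ehz}{c_{\mathrm{EHZ}}}
\newcommand{\uc}{\underline{c}}
\newcommand{\oc}{\overline{c}}

\title[Contact squeezing of convex domains]{Contact squeezing of convex domains:\\
closed characteristics versus positive loops}
\author{Claude}
\date{Autonomous unpublished manuscript}

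\begin{document}

\begin{abstract}
Eliashberg, Kim and Polterovich (2006) discovered that the prequantization of a
ball in $\R^{2n}$, $n\ge 2$, is flexible when the ball is small and rigid when it
is large. At what size does the transition occur for other shapes? We settle this
for all convex domains: the prequantization of $U$ can be contactly squeezed into
arbitrarily thin tubes exactly when the shortest closed characteristic of $\p U$
has action at most $1$. Thus the contact squeezing number of a convex domain is
its Ekeland--Hofer--Zehnder capacity. The criterion extends to all fiberwise
convex domains. Its counterpart for contact transformations is a formula for the
minimal period of a convex Reeb flow on the sphere in terms of null-homotopies of
positive loops. The squeezing is explicit and is built from a single closed
characteristic. For a domain which need not be convex, we show that displacement
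energy less than $1$ suffices after taking the product with a plane.
\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec-intro}

\subsection{Contact (non)-squeezing of convex domains}\label{subsec-convex}

We work in $\R^{2n}=\C^n$ with the symplectic form $\omega=dp\wedge dq$ and its
primitive $\alpha=\frac12(p\,dq-q\,dp)$, so that $\alpha_x(y)=\frac12\omega(x,y)$.
Let $V=\R^{2n}\times S^1$, $S^1=\R/\Z$, carry the contact structure
$\ker(dt-\alpha)$. The \emph{prequantization} of $U\subset\R^{2n}$ is
$\wh U=U\times S^1$. Put
\[
B(R)=\{\pi|z|^2<R\},\qquad C(R)=\{\pi|z_1|^2<R\}.
\]
A compact subset of $V$ \emph{can be squeezed} into an open set if a compactly
supported contact isotopy carries it there. Following \cite{EKP}, an open subset
of $V$ is \emph{negligible} if each of its compact subsets can be squeezed into
$\wh B(r)$ for every $r>0$. \emph{Throughout the paper $n\ge2$.} In dimension
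three even a smaller round tube is out of reach \cite{El}.

Eliashberg, Kim and Polterovich proved that $\wh C(1)$ is negligible and that
$\wh B(R)$ is not negligible for $R>1$ \cite[Theorems 1.6 and 1.2]{EKP}. The rigid
side of this picture has since been developed by Sandon \cite{Sa}, Chiu
\cite{Chiu}, Fraser \cite{Fr} and others; see the survey \cite{Ul}. On the flexible
side, the available way to see that $\wh U$ is negligible has been to fit $U$
symplectically into the cylinder $C(1)$. Here we replace this sufficient condition
by a necessary and sufficient one for every convex $U$.

If $U$ is a bounded convex domain with smooth boundary, its
\emph{Ekeland--Hofer--Zehnder capacity} $\ehz(U)$ is the least action
$\int_\g\alpha$ of a closed characteristic $\g$ of $\p U$. This number is monotone
under inclusions \cite{HZ}. For an arbitrary convex open set, $\ehz$ is the
supremum over such subdomains.

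\begin{thm}[Squeezing threshold]\label{thm-convex}
Let $U\subset\R^{2n}$ be a convex open set. Then $\wh U$ is negligible if and only
if $\ehz(U)\le1$.
\end{thm}

The ``only if'' part is known: it follows from Sandon's contact capacity
\cite{Sa}. The new part is that nothing else obstructs squeezing.

\begin{exam}
Let $K\subset\R^n$ be a smooth strictly convex domain and $U=\{q\in K,\ |p|<1\}$.
Then $\ehz(U)$ is the length of the shortest closed billiard trajectory in $K$
\cite{AO}. So $\wh U$ is negligible exactly when $K$ has a closed billiard
trajectory of length at most $1$.
\end{exam}

\subsection{The squeezing number and symplectic capacities}\label{subsec-capac}

The \emph{contact squeezing number} $sq(U)$ of a bounded domain is the infimum of
those $b>0$ for which the prequantization of $b^{-1/2}U$ is negligible. It was
introduced in \cite{EKP}, where Theorem 1.7 gives the bounds
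\begin{equation}\label{eq-ekp}
\uc(U)\le sq(U)\le\oc(U).
\end{equation}
Here $\uc$ and $\oc$ are the Gromov width and the cylindrical capacity, both
defined with Hamiltonian isotopies of $\R^{2n}$. Theorem \ref{thm-convex} turns
these bounds into a formula.

\begin{cor}\label{cor-sq}
$sq(U)=\ehz(U)$ for every bounded convex domain $U\subset\R^{2n}$.
\end{cor}

This would follow from \eqref{eq-ekp} if all normalized capacities agreed on
convex domains, as the strong form of Viterbo's conjecture predicted. That
conjecture is false: Haim-Kislev and Ostrover \cite{HKO} found convex domains with
$\uc<\ehz$. The equality $\oc=\ehz$ holds for convex domains in $\R^4$, by the work
of Edtmair \cite{Ed} and of Abbondandolo, Edtmair and Kang \cite{AEK}, which rests
on holomorphic curves. So the case $n=2$ of Theorem \ref{thm-convex} can be deduced
from those papers. For $n\ge3$ we know of no proof that $\oc=\ehz$. The two
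capacities are comparable up to a universal factor for centrally symmetric bodies
\cite{GO}, and up to a factor depending on $n$ in general. Our argument is the same
in all dimensions and does not embed $U$ into a cylinder.

\subsection{Fiberwise convex domains}\label{subsec-fiberwise}

The natural setting for the result is wider. Write
$\R^{2n}_*=\R^{2n}\setminus\{0\}$. A \emph{contact Hamiltonian} is a smooth function
$E(x,t)=E_t(x)$ on $\R^{2n}_*\times S^1$ which is positively homogeneous of degree
$2$ in $x$. We extend it by zero to $x=0$. Hamiltonian vector fields are defined by
$\omega(\,\cdot\,,\sgrad E_t)=dE_t$. A positive $E$ determines the \emph{fiberwise
starshaped} domain
\[
D(E)=\{E<1\}\subset V.
\]
We call it \emph{fiberwise convex} if all the sets $\{E_t<1\}$ are convex. Put
\[
c(E)=\inf\bigl\{\lambda>0:\ \dot x=\lambda\sgrad E_t(x)\ \text{has a
$1$--periodic solution in}\ \R^{2n}_*\bigr\}.
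\]
This number is positive. Indeed, a solution with $|x(0)|=1$ satisfies
$\omega(x(0),\dot x(t))=2\lambda E_t(x(0))+O(\lambda^2)$, so it cannot close up
when $\lambda$ is small. By compactness the infimum is attained whenever it is
finite. If $E$ does not depend on $t$ and $U=\{E<1\}$ is convex, then
$D(E)=\wh U$ and $c(E)=\ehz(U)$.

\begin{thm}\label{thm-fiberwise}
A fiberwise convex domain $D(E)$ is negligible if and only if $c(E)\le1$.
\end{thm}

Applying this to slight dilates of the source domain, we solve the squeezing
problem for every pair of such domains whose target lies below the threshold.

\begin{cor}
Let $D(E)$ and $D(E')$ be fiberwise convex, with $c(E')\le1$. The closure of $D(E)$
can be squeezed into $D(E')$ if and only if $c(E)<1$.
\end{cor}

\subsection{The depth of a positive loop}\label{subsec-depth}

Contactomorphisms of the standard sphere $S^{2n-1}$ are the same as
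symplectomorphisms of $\R^{2n}_*$ which commute with positive dilations. A loop of
them is \emph{positive} if its contact Hamiltonian is. The sphere admits
contractible positive loops \cite[Theorem 1.10]{EKP}; that is, it is not orderable
in the sense of \cite{EP}. In contracting such a loop one has to pass through loops
whose Hamiltonians are somewhere negative, and one may ask how negative they must
be.

Let $\Delta=\{f_{t,s}\}$ be a homotopy of loops based at $\id$, from the constant
loop ($s=0$) to a positive loop ($s=1$). Let $F_s$ be the Hamiltonian of the loop
$t\mapsto f_{t,s}$. A contact form on the sphere is the restriction of $\alpha$ to a
hypersurface $\{E=1\}$, with $E$ positive and independent of $t$. The \emph{depth}
of $\Delta$ with respect to this form is
\[
\mu_E(\Delta)=-\min_{x,t,s}\frac{F_s(x,t)}{E(x)} .
\]

\begin{thm}\label{thm-depth}
If $\{E<1\}$ is convex, then $\inf_\Delta\mu_E(\Delta)$ equals the minimal period of
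a closed Reeb orbit on $\{E=1\}$.
\end{thm}

The case of the round sphere is \cite[Theorem 1.11]{EKP}.

\subsection{Beyond convexity}\label{subsec-beyond}

For domains of arbitrary shape we have a result at the cost of one extra plane. Let
$e(U)$ be the displacement energy of $U$: the infimum of
$\int_0^1(\max H_t-\min H_t)\,dt$ over compactly supported Hamiltonians whose
time-one map displaces $U$.

\begin{thm}\label{thm-energy}
If $U\subset\R^{2n-2}$ is a bounded open set with $e(U)<1$, then the
prequantization of $U\times\R^2$ is negligible.
\end{thm}

When $U$ is a ball, this gives back the negligibility of $\wh C(1)$.

\subsection{Closed characteristics versus squeezing}\label{subsec-versus}

Call a smooth map $\g\colon S^1\to\R^{2n}$ a \emph{transverse loop} if
$\omega(\g,\dot\g)>0$. For such a loop put
\begin{equation}\label{eq-data}
a(t)=\tfrac12\,\omega(\g(t),\dot\g(t)),\qquad
\ell_t(x)=\omega(x,\dot\g(t)),\qquad
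E_\g=\frac{\max(\ell,0)^2}{4a}.
\end{equation}
The set $\{E_\g<1\}\subset V$ is a family of half-spaces. All our squeezing results
for convex domains come from the next theorem, in which convexity plays no role.

\begin{thm}[Squeezing along a transverse loop]\label{thm-loop}
Let $E$ be a contact Hamiltonian with $E>E_\g$ on $\R^{2n}_*\times S^1$ for some
transverse loop $\g$. Then the closure of $D(E)$ can be squeezed into $\wh B(r)$ for
every $r>0$, through fiberwise starshaped domains.
\end{thm}

\begin{proof}[Sketch of the proof]
The symplectization of $V$ is $\{(x,t,\tau):\tau>0\}$ with the Liouville form
$\tau\,dt-\alpha$. The part lying over the closure of $D(E)$ is the cone
$\{\tau\ge E\}$. The loops of translations by $-s\g(t)$ define a Hamiltonian flow
\[
(x,t,\tau)\longmapsto\bigl(x-s\g(t),\ t,\ \tau-s\ell_t(x)+s^2a(t)\bigr).
\]
The minimum of the last coordinate over $s\ge0$ is $\tau-E_\g$. Hence the flow
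drives our cone to $\tau=+\infty$ and never takes it out of the symplectization.
This does not yet move anything in $V$, because the Hamiltonian of the flow has
degree $1$ in $x$ rather than $2$. The main step is to multiply it by a second
function of degree $1$ in such a way that the cone still moves upward. The resulting
contact flow compresses the domain onto an annulus whose outer boundary is an
isotropic circle. Finally, since $n\ge2$, there is room to wind this circle into a
spiral, and this pulls the annulus into a thin tube.
\end{proof}

The complete proof is given in Section \ref{sec-loop}. On the rigid side we use the
following statement, which is proved in Section \ref{sec-rigid} by means of Sandon's
spectral invariant.

\begin{prop}\label{prop-rigid}
If $E$ is a positive contact Hamiltonian with $c(E)>1$, then $D(E)$ is not
negligible.
\end{prop}

\begin{proof}[Theorem \ref{thm-loop} and Proposition \ref{prop-rigid} $\Rightarrow$
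Theorem \ref{thm-fiberwise}]
Suppose that $D(E)$ is fiberwise convex and that $c=c(E)$ is finite. Let $\g$ be a
$1$--periodic solution of $\dot x=c\sgrad E_t(x)$ in $\R^{2n}_*$. Then
$\ell_t=c\,dE_t|_{\g(t)}$, and $a(t)=cE_t(\g(t))>0$ by Euler's formula. The function
$\sqrt{E_t}$ is convex and homogeneous of degree $1$, so it dominates its
differential at $\g(t)$. In other words
$\ell_t(x)\le2c\sqrt{E_t(\g(t))E_t(x)}$, which gives
\begin{equation}\label{eq-convex}
E_\g\le c(E)\,E .
\end{equation}
Assume that $c(E)\le1$. A compact subset of $D(E)$ lies in $D(\lambda E)$ for some
$\lambda>1$, and Theorem \ref{thm-loop} applies to $\lambda E$. So $D(E)$ is
negligible. The converse is Proposition \ref{prop-rigid}.
\end{proof}

\begin{proof}[Theorem \ref{thm-fiberwise} $\Rightarrow$ Theorem \ref{thm-convex}]
Translations of $\R^{2n}$ lift to contact isotopies of $V$, which can be cut off
away from any compact set. So Theorem \ref{thm-fiberwise} contains the case of a
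smooth bounded convex domain. Such domains exhaust $U$, and $\wh U$ is negligible
exactly when all of their prequantizations are.
\end{proof}

\subsection{A guide for the reader}

Section \ref{sec-action} recalls from \cite{EKP} how loops of contactomorphisms of
the sphere move domains in $V$. Section \ref{sec-loop} contains the main
construction and proves Theorems \ref{thm-loop} and \ref{thm-depth}. Sections
\ref{sec-rigid} and \ref{sec-energy} prove Proposition \ref{prop-rigid} and Theorem
\ref{thm-energy}; both are independent of Section \ref{sec-loop}. Section
\ref{sec-disc} gives two further consequences and lists what remains open.

Several of our ingredients have a history. The inequality \eqref{eq-convex} is the
one behind Clarke's dual action principle \cite{Cl}. The action of Hamiltonian loops
on $\R^{2n}\times T^*S^1$ is the suspension construction, used for stable
displacement by Polterovich \cite{Po}. Producing a contact vector field transverse to
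a hypersurface from a Lyapunov function of its characteristic foliation is an idea of
Giroux's convexity theory \cite{Gi}. Contact flows which compress onto isotropic sets
were applied to groups of contactomorphisms by Courte and Massot \cite{CM}, and to
positive loops by Hedicke and Shelukhin \cite{HS}. The spiral is a standard device of
convex integration; see \cite{PPP} for a related use. The loop in Section
\ref{sec-energy} is a form of the commutator trick of Sikorav \cite{Si} and of
Eliashberg and Polterovich \cite{EP93}. The new step is the homogenization in Lemmas
\ref{lem-P} and \ref{lem-fund}, which turns the translation flow into a contact flow
with no loss in the constant.

\section{Loops of contactomorphisms acting on domains}\label{sec-action}

From now on a \emph{loop} $\psi=\{\psi_t\}_{t\in S^1}$ is a smooth family of
symplectomorphisms of $\R^{2n}_*$ commuting with positive dilations. We do not
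require that $\psi_0=\id$. Each $\psi_t$ preserves $\alpha$. A \emph{homotopy} is a
smooth family of loops starting at the constant loop $\id$. Put
\[
G_\psi(x,t)=\alpha\bigl(\p_t\psi_t(x)\bigr).
\]
This is the Hamiltonian of the loop, evaluated at the moving point $\psi_t(x)$. Thus
$\psi$ is positive exactly when $G_\psi>0$. Products of loops and compositions with
functions are taken for each $t$ separately. We have
\begin{equation}\label{eq-product}
G_{\psi'\psi}=G_\psi+G_{\psi'}\circ\psi .
\end{equation}
It follows that the formula
\[
\psi_\#E=(E+G_\psi)\circ\psi^{-1}
\]
defines an action of the group of loops on contact Hamiltonians. The action preserves
inequalities between Hamiltonians.

\begin{lemma}[cf.\ {\cite[Proposition 2.1]{EKP}}]\label{lem-embed}
The map
\[
\Phi_\psi(x,t)=\Bigl(\frac{\psi_t(x)}{\sqrt{1+G_\psi(x,t)}},\ t\Bigr)
\]
is a contact embedding of $\{x\neq0,\ 1+G_\psi>0\}$ into $V$. The same is true if the
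$\psi_t$ are defined only on an open cone in $\R^{2n}_*$.
\end{lemma}

\begin{proof}
The pull-back of $\alpha$ under $(x,t)\mapsto\psi_t(x)$ is $\alpha+G_\psi\,dt$. Hence
the diffeomorphism $(x,t,\tau)\mapsto(\psi_t(x),t,\tau+G_\psi(x,t))$ preserves
$\tau\,dt-\alpha$. It commutes with the scalings
$(x,t,\tau)\mapsto(\sqrt\kappa\,x,t,\kappa\tau)$, and $\Phi_\psi$ is the induced map
on the slice $\tau=1$.
\end{proof}

\begin{lemma}\label{lem-squeeze}
Let $E$ be a positive contact Hamiltonian and let $\psi^s$, $s\in[0,1]$, be a homotopy
with $\psi^s_\#E>0$ for all $s$. Then there is a compactly supported contact isotopy
$\Psi_s$ of $V$ with $\Psi_s(D(E))=D(\psi^s_\#E)$.
\end{lemma}

\begin{proof}
On the compact hypersurface $\{E=1\}$ we have $1+G_{\psi^s}=E+G_{\psi^s}>0$. So the
maps $\Phi_{\psi^s}$ form a contact isotopy of a neighborhood of this hypersurface,
and they carry it onto $\{\psi^s_\#E=1\}$. Cut off the contact Hamiltonian of this
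isotopy near the moving hypersurface. The resulting ambient isotopy takes the bounded
side of the hypersurface to the bounded side of its image.
\end{proof}

\begin{lemma}\label{lem-derivative}
Let $h$ be a contact Hamiltonian. For each fixed $t$, let $\psi^s_t$, $s\in\R$, be the
flow of the autonomous Hamiltonian $h_t$. Then
$\p_sG_{\psi^s}=(\p_th)\circ\psi^s$.
\end{lemma}

\begin{proof}
The flows are complete by homogeneity, and $\alpha(\sgrad h_t)=h_t$. Evaluate
$\omega=d\alpha$ on the pair $(\p_s\psi,\p_t\psi)$. On the one hand we get
$\p_sG_{\psi^s}-\p_t(h_t\circ\psi^s_t)$. On the other hand we get
$\omega(\sgrad h_t,\p_t\psi)=-dh_t(\p_t\psi)$. The formula follows.
\end{proof}

\section{Squeezing along a transverse loop}\label{sec-loop}

Fix a transverse loop $\g$ and a contact Hamiltonian $E>E_\g$. Besides the functions
\eqref{eq-data} we use the linear function
\[
f_t(x)=\omega(\g(t),x).
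\]
It satisfies
\begin{equation}\label{eq-f}
\sgrad f_t=-\g(t),\qquad \p_tf=-\ell,\qquad f_t(\g(t))=0,\qquad
\ell_t(\g(t))=2a(t).
\end{equation}
Below, $d$ denotes the differential in $x$, and $dP(\g)$ is the derivative of $P_t$ in
the direction of the constant vector $\g(t)$.

\subsection{Some preparations}

We first replace $E$ by a smaller Hamiltonian along whose flow $f$ strictly increases.

\begin{lemma}\label{lem-P}
There is a contact Hamiltonian $P$ with $0<P<E$ and
\begin{equation}\label{eq-monotone}
dP(\g)>\ell\qquad\text{on }\ \R^{2n}_*\times S^1 .
\end{equation}
\end{lemma}

\begin{proof}
Write $x=y+\frac{\ell}{2a}\g$, so that $y\in\ker\ell_t$. In the coordinates $(y,\ell)$
the derivative in the direction $\g$ is $2a\,\p_\ell$. For $\e>0$ put
\[
w=\sqrt{\ell^2+\e|y|^2},\qquad u=\frac{\ell+w}{2},\qquad
P=\frac{u^2}{4a}+\e\,(\ell^2+|y|^2).
\]
Then $P$ is smooth and positive for $x\neq0$, and homogeneous of degree $2$. As
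$\e\to0$ it converges to $E_\g$ uniformly on $\{|x|=1\}\times S^1$. We take $\e$ so
small that $P<E$ and $4a\e<1$. Since $\p_\ell u=u/w$,
\[
dP(\g)=\frac{u^2}{w}+4a\e\,\ell .
\]
If $\ell>0$, this exceeds $\ell$ because $u^2\ge\ell w$. If $\ell=0$, it equals
$w/4>0$. If $\ell<0$, it is at least $4a\e\ell>\ell$.
\end{proof}

\subsection{Fundamental Lemma on compression to an annulus}

\begin{lemma}[Fundamental Lemma]\label{lem-fund}
Let $P$ be a positive contact Hamiltonian satisfying \eqref{eq-monotone}. There is a
homotopy $\psi^s$, $s\in[0,\infty)$, such that the Hamiltonians $P^s=\psi^s_\#P$
increase with $s$, and
\[
\lim_{s\to\infty}P^s(x,t)=
\begin{cases}
a(t)\,r^2&\text{if }x=-r\g(t)\text{ with }r>0,\\
+\infty&\text{for all other }x\neq0.
\end{cases}
\]
\end{lemma}

Geometrically, the domains $D(P^s)$ shrink to the annulus formed by the points
$(-r\g(t),t)$ with $0\le r\le a(t)^{-1/2}$.

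\begin{proof}
{\bf Step 1: the flow.} For $\delta>0$ consider the contact Hamiltonian
\[
h=f\sqrt{f^2+\delta^2P}.
\]
Its partial derivatives with respect to $f$ and $P$ are
\begin{equation}\label{eq-partials}
h_f=\frac{2f^2+\delta^2P}{\sqrt{f^2+\delta^2P}}\ \ge\ \delta\sqrt P,\qquad
h_P=\frac{\delta^2f}{2\sqrt{f^2+\delta^2P}},\qquad |h_P|\le\frac{\delta^2}{2}.
\end{equation}
Put $K=\p_th-dP(\sgrad h)$. By \eqref{eq-f}, and because $dP(\sgrad P)=0$,
\[
K=h_f\cdot\bigl(dP(\g)-\ell\bigr)+h_P\cdot\p_tP .
\]
By \eqref{eq-monotone}, homogeneity and compactness, there are $b_1,b_2>0$,
independent of $\delta$, with $dP(\g)-\ell\ge b_1\sqrt P$ and $|\p_tP|\le b_2P$. Thus
$K\ge(b_1\delta-b_2\delta^2/2)P$. We fix $\delta$ so small that
\begin{equation}\label{eq-K}
K\ge mP\qquad\text{for some }m>0 .
\end{equation}
Let $\psi^s_t$ be the flow of $h_t$, as in Lemma \ref{lem-derivative}. That lemma
gives
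\[
\p_s\bigl(P+G_{\psi^s}-P\circ\psi^s\bigr)=K\circ\psi^s .
\]
Integrating and composing with $\psi^{-s}$, we obtain
\begin{equation}\label{eq-integral}
P^s(x,t)=P(x,t)+\int_0^sK\bigl(\psi_t^{-\sigma}(x),t\bigr)\,d\sigma .
\end{equation}
In particular $P^s$ increases with $s$.

\medskip
{\bf Step 2: where the limit is finite.} Fix $t$ and $x\neq0$, and suppose that
$P^s(x,t)$ stays bounded. By \eqref{eq-K} and \eqref{eq-integral}, the backward
trajectory $\psi_t^{-\sigma}(x)$ accumulates at the origin. The function $h_t$ is
constant along this trajectory and tends to $0$ at the origin. So $h_t$, and with it
$f_t$, vanishes on the whole trajectory. On the hyperplane $\{f_t=0\}$, formulas
\eqref{eq-f} and \eqref{eq-partials} give
\begin{equation}\label{eq-hyperplane}
\sgrad h_t=-\delta\sqrt P\,\g(t),\qquad \p_th=-\delta\sqrt P\,\ell .
\end{equation}
Hence the backward trajectory lies on the half-line $x+\R_{\ge0}\,\g(t)$. This
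half-line contains the origin only if $x=-r\g(t)$ with $r>0$.

\medskip
{\bf Step 3: the value of the limit.} By \eqref{eq-hyperplane}, the trajectory through
$-r\g(t)$ has the form $-\varrho(\sigma)\g(t)$, where $\varrho(0)=r$ and
$\varrho'=\delta\sqrt P$. Here $\delta\sqrt P$ is a fixed positive multiple of
$\varrho$, so $\varrho(-s)\to0$ as $s\to\infty$. Along the trajectory
$\ell=-2a\varrho$, and so $\p_th=2a\varrho\varrho'$. Lemma \ref{lem-derivative} now
yields
\[
P^s(-r\g(t),t)=P\bigl(-\varrho(-s)\g(t),t\bigr)+a(t)\bigl(r^2-\varrho(-s)^2\bigr).
\]
The right hand side tends to $a(t)r^2$.
\end{proof}

\subsection{Loops of symplectic matrices}

The next lemma is the only place in the proof of Theorem \ref{thm-loop} where we use
that $n\ge2$.

\begin{lemma}\label{lem-linear}
For every $M>0$ there is a homotopy $A^\sigma$, $\sigma\in[0,1]$, of loops of linear
symplectic maps such that, for all $t$ and $\sigma$,
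\[
a(t)+G_{A^\sigma}(\g(t),t)>0
\qquad\text{and}\qquad
a(t)+G_{A^1}(\g(t),t)>M\,|A^1_t\g(t)|^2 .
\]
\end{lemma}

\begin{proof}
The vectors $\g(t)$ and $\dot\g(t)$ span a symplectic plane. The skew-orthogonal
complements of these planes form a symplectic vector bundle of rank $2n-2\ge2$ over
the circle. Such a bundle is trivial, so it has sections $e_1,e_2$ with
$\omega(e_1,e_2)=1$. For a large integer $N$ put
\[
v(t)=\cos(2\pi Nt)\,e_1(t)+\sin(2\pi Nt)\,e_2(t).
\]
Then $|v|=O(1)$ and $\omega(v,\dot v)=2\pi N+O(1)$ as $N\to\infty$. We have
$\omega(v,\g)=\omega(v,\dot\g)=0$, and differentiating the first identity gives
$\omega(\dot v,\g)=0$. Define
\[
A^\sigma_tx=x+\frac{\sigma}{2a}\bigl(\omega(x,\dot\g)\,v+\omega(x,v)\,\dot\g\bigr).
\]
The operator in brackets is infinitesimally symplectic, and its square is zero because
$\omega(v,\dot\g)=0$. Hence $A^\sigma_t$ is symplectic. It sends $\g$ to
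$\g^\sigma=\g+\sigma v$. Therefore
\[
G_{A^\sigma}(\g,t)=\tfrac12\,\omega\bigl(A^\sigma\g,(\p_tA^\sigma)\g\bigr)
=\tfrac12\,\omega(\g^\sigma,\dot\g^\sigma)-\tfrac12\,\omega(\g,\dot\g)
=\tfrac12\,\sigma^2\,\omega(v,\dot v).
\]
Since $|A^1\g|=|\g+v|$ is bounded independently of $N$, both inequalities hold when
$N$ is large.
\end{proof}

\subsection{The main construction}

\begin{thm}\label{thm-main}
Let $E>E_\g$. For every $M>0$ there is a homotopy $\varphi^s$, $s\in[0,1]$, such that
$\varphi^s_\#E>0$ for all $s$ and $\varphi^1_\#E>M|x|^2$.
\end{thm}

Together with Lemma \ref{lem-squeeze}, this proves Theorem \ref{thm-loop}.

\begin{proof}
Take $P$ from Lemma \ref{lem-P}. As $P<E$, it suffices to prove the statement for $P$.
Take $\psi^s$ and $P^s$ from Lemma \ref{lem-fund}, and $A^\sigma$ from Lemma
\ref{lem-linear}. Consider the continuous functions
\begin{equation}\label{eq-dini}
P^s+G_{A^\sigma}\qquad\text{and}\qquad P^s+G_{A^1}-M|A^1x|^2
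\end{equation}
on the compact set $\{(x,t,\sigma):|x|=1\}$. They increase with $s$. Their pointwise
limits are positive. Indeed, off the ray through $-\g(t)$ the limits are $+\infty$. On
this ray positivity follows from Lemma \ref{lem-linear}, because $G_{A^\sigma}$ and
$|A^1x|^2$ are quadratic forms in $x$. The open sets where both functions are positive
therefore increase and cover a compact set. So both functions \eqref{eq-dini} are
positive everywhere for some $s=s_0$.

Now run first through the loops $\psi^s$, $0\le s\le s_0$, and then through the loops
$A^\sigma\psi^{s_0}$, $0\le\sigma\le1$. On the first part $\psi^s_\#P\ge P>0$. On the
second part
\[
(A^\sigma\psi^{s_0})_\#P=(P^{s_0}+G_{A^\sigma})\circ(A^\sigma)^{-1}.
\]
This is positive for all $\sigma$, and exceeds $M|x|^2$ for $\sigma=1$. A change of the
homotopy parameter makes the family smooth at the junction.
\end{proof}

\subsection{Proof of Theorem \ref{thm-depth}}

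Here $E$ does not depend on $t$, and the minimal period is $c=c(E)$.

\medskip
{\bf The upper bound.} Fix $\lambda>c$. Let $\theta$ be a positive contractible loop
based at $\id$ \cite[Theorem 1.10]{EKP}. Let $\theta^{(s)}$ be a homotopy from the
constant loop to $\theta$, and choose $M$ with $G_{\theta^{(s)}}\ge-M|x|^2$ for all
$s$.

We claim that for every $j\ge1$ the loop $t\mapsto\theta_{jt}$ can be reached by a
homotopy through loops $\kappa$ with $G_\kappa\ge-M|x|^2$. By \eqref{eq-product}, the
loops $\theta^i\theta^{(s)}$, $0\le i<j$, satisfy this bound. They lead from the
constant loop to the pointwise power $\theta^j$. Next, deform the parametrizations of
the $j$ factors of $\theta^j$, through non-decreasing ones, until the factors move on
disjoint intervals of time. The result is a non-decreasing reparametrization of
$t\mapsto\theta_{jt}$, and we deform it to the linear one. All loops in these last two
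stages are non-negative, and the claim follows.

By \eqref{eq-convex} we may apply Theorem \ref{thm-main} to $\lambda E$. We get a
homotopy $\varphi^s$ ending at a loop $\varphi$, with
\[
G_{\varphi^s}>-\lambda E\qquad\text{and}\qquad G_\varphi-M|\varphi_t(x)|^2>-\lambda E .
\]
Continue it by the loops $\kappa\varphi$, with $\kappa$ as in the claim. By
\eqref{eq-product}, $G_{\kappa\varphi}>-\lambda E$ throughout. The final loop
$\theta_{jt}\varphi_t$ has
$G=G_\varphi+j\,G_\theta(\varphi_t(x),jt)$, which is positive for large $j$.

Denote the whole homotopy by $\chi^s$, and put
$f_{t,s}=(\chi^s_{-t})^{-1}\chi^s_0$. These loops are based at $\id$, and their
Hamiltonians are $F_s(x,t)=G_{\chi^s}(x,-t)$. So $\Delta=\{f_{t,s}\}$ is a homotopy
from the constant loop to a positive one, and $\mu_E(\Delta)\le\lambda$.

\medskip
{\bf The lower bound.} Put $A(R)=\{E<R\}\times S^1$. By \cite[Theorem 1.19(i)]{EKP},
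if $F_s>-\mu E$ for some $\mu>0$ and all $s$, then there is $b>0$ such that the closure
of $A(R)$ can be squeezed into $A(R/(1+bR))$ for all $R<1/\mu$. Iteration shows that
$A(R)$ is then negligible. If $\mu_E(\Delta)<c$, we may choose
$\mu_E(\Delta)<\mu<1/R<c$. But $A(R)=D(E/R)$ and $c(E/R)=Rc>1$, which contradicts
Proposition \ref{prop-rigid}. \qed

\section{Non-squeezing in the absence of periodic orbits}\label{sec-rigid}

In this section we prove Proposition \ref{prop-rigid}. The argument adapts the
comparison between the capacities of Hofer--Zehnder and Viterbo to domains which are
not products.

Let $\phi$ be a contactomorphism of $V$ which is isotopic to the identity with compact
support, and lift it to $\R^{2n}\times\R$ along the isotopy. A point $(x,t)$ is a
\emph{translated point of action $T$} if the lift sends it to $(x,t+T)$ and preserves
the form $dt-\alpha$ there. Building on Viterbo's invariants \cite{Vi}, Sandon
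\cite{Sa} assigns to $\phi$ a real number $c^+(\phi)$ with the following properties.
\begin{itemize}
\item[(S1)] It is the action of a translated point, and it varies continuously in
smooth families.
\item[(S2)] It is positive if $\phi$ is generated by a non-negative function of $x$
alone which is not identically zero.
\item[(S3)] The integer $\lceil c^+(\phi)\rceil$ is invariant under conjugation by such
contactomorphisms. It is at most $1$ if $\phi$ is generated by a Hamiltonian supported
in $\wh B(r)$ with $r<1$.
\end{itemize}
By (S3), it suffices to find $\phi$ with $c^+(\phi)>1$ which is generated by a
Hamiltonian compactly supported in $D(E)$.

\medskip
{\bf Step 1.} Choose $1<\lambda_1<c(E)$ and a small $\lambda_0\in(0,\frac12)$. Join
$\lambda_1E$ to $\lambda_0E$ by scaling, and then join $\lambda_0E$ to
$\lambda_0\pi|x|^2$ linearly. This gives a smooth family $E^r$, $r\in[0,1]$, of positive
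contact Hamiltonians. None of them has a $1$--periodic orbit in $\R^{2n}_*$. On the first
part this holds by the definition of $c(E)$. On the second part it holds because
$\lambda_0$ is small, as in Section \ref{subsec-fiberwise}.

For small $\eta>0$ choose a smooth function $\beta\colon[0,\infty)\to[0,1]$ such that
\begin{itemize}
\item $-1\le\beta'\le0$, and $\beta'<0$ wherever $0<\beta<\beta(0)$;
\item $\beta$ is constant near $0$, equals $1-s$ for $s\in[\eta,1-\eta]$, and vanishes for
$s\ge1+\eta$;
\item $\beta$ is convex on $[\eta,\infty)$.
\end{itemize}
Let $\phi^r$ be the time-$2$ map of the contact flow on $V$ generated by $\beta(E^r)$ with
respect to $dt-\alpha$. If $1+\eta<\lambda_1$, the Hamiltonian of $\phi^0$ is compactly
supported in $D(E)$. The Hamiltonian of $\phi^1$ is $\beta(\lambda_0\pi|x|^2)$. Since
$2\lambda_0<1$, the translated points of $\phi^1$ lie over critical points of this
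function, so their actions are $0$ and $2\beta(0)$. By (S1) and (S2),
$c^+(\phi^1)=2\beta(0)>1$.

\medskip
{\bf Step 2.} We claim that for small $\eta$ no $\phi^r$ has a translated point of action
$1$. On the symplectization, with the Liouville form $\tau\,dt-\alpha$, the flow is
generated by $H=\tau\beta(s)$, where $s=E^r/\tau$. Its equations are
\[
\dot t=\beta+s|\beta'|,\qquad \dot\tau=|\beta'|\,\p_tE^r,\qquad
\dot x=|\beta'|\sgrad E^r_t .
\]
A translated point of action $1$ gives a closed orbit of period $2$ along which $t$
increases by $1$. The orbit is not constant, so $H>0$ on it, and $t$ can be used as its
parameter. In the region $s\le1-\eta$ we have $\dot t\ge1-\eta>\frac12$. So the orbit must
leave this region, and at some point of it $\beta(s)\le\eta$.

Choose $C$ with $|\p_tE^r|\le CE^r$ for all $r$. Then
$|\dot\tau|\le C\tau s|\beta'|\le C\tau\dot t$, so $\tau$ changes along the orbit by a
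factor of at most $e^C$. As $H$ is conserved, $\beta(s)\le e^C\eta$ on the whole orbit.
Hence $s=1+O(\eta)$. Convexity gives
$\beta(s)\le(1+\eta-s)|\beta'(s)|=O(\eta)|\beta'(s)|$. Therefore
\[
\frac{dx}{dt}=\frac{|\beta'|}{\beta+s|\beta'|}\,\sgrad E^r_t
=\bigl(1+O(\eta)\bigr)\sgrad E^r_t .
\]
Suppose that such orbits exist for a sequence $\eta\to0$. Rescale them so that $|x(0)|=1$.
A subsequence converges to a $1$--periodic orbit of some $E^r$ in $\R^{2n}_*$. This
contradicts Step 1 and proves the claim.

By (S1), the continuous function $r\mapsto c^+(\phi^r)$ never takes the value $1$. Hence
$c^+(\phi^0)>1$. \qed

\section{Displacement as a squeezing tool}\label{sec-energy}

Here we prove Theorem \ref{thm-energy}. We move the domain far from the origin, to a place
where every Hamiltonian loop of $\R^{2n-2}$ is closely imitated by a homogeneous loop.

It suffices to squeeze $X_0\times\mathcal D\times S^1$, where $X_0\subset U$ is compact and
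$\mathcal D\subset\R^2$ is a closed disc. Let $X\subset U$ be a compact neighborhood of
$X_0$. Let $\phi_r$, $r\in[0,1]$, be a compactly supported Hamiltonian isotopy which
displaces $U$ and whose Hamiltonian $H$ satisfies $\int(\max H_r-\min H_r)\,dr=L<1$. Fix
$L'\in(L,1)$.

\medskip
{\bf Step 1: Hamiltonian loops.} Let $k^\sigma$ be the flow of a function which is
compactly supported in $U$ and equals $1$ near $X$. For $s\ge0$, let $\lambda^s$ be the loop
traced by $k^{-\sigma}\phi_r$ as $(r,\sigma)$ runs around the rectangle with successive
vertices $(0,0)$, $(1,0)$, $(1,s)$, $(0,s)$. For $s\in[-1,0]$, let $\lambda^s$ follow
$\phi_r$ up to $r=1+s$ and return. We parametrize these loops smoothly in $(s,t)$. The loop
$\lambda^{-1}$ is constant.

Let $g^s_t(y)$ be the value of the compactly supported Hamiltonian of $\lambda^s$ at the
moving point $\lambda^s_t(y)$. We claim that
\[
\int_0^1\min_Xg^s_t\,dt\ \ge\ \max(s,0)-L .
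\]
Indeed, the two sides of the rectangle along which $r$ varies contribute at least
$\int\min H_r\,dr$ and $-\int\max H_r\,dr$. The side $r=1$ contributes $0$, since
$\phi_1(X)$ is disjoint from $U$. The side $r=0$ contributes $s$.

Choose functions $b^s(t)<\min_Xg^s_t$, smooth in $(s,t)$, whose mean values satisfy
$\bar b^s>\max(s,0)-L'$, and such that $b^{-1}$ is constant.

\medskip
{\bf Step 2: homogeneous loops.} Write $x=(x',w)\in\R^{2n-2}\times\C$, and let $T>0$. On
the cone $\{w\neq0\}$ use the coordinates
\[
u=\frac{\pi|w|^2}{T},\qquad z=\frac{T\arg w}{2\pi}\in\R/T\Z,\qquad y=\frac{x'}{\sqrt u}.
\]
In them $\alpha=u\,(\alpha'+dz)$, where $\alpha'$ is the Liouville form of $\R^{2n-2}$ in
the variable $y$. The loops $\lambda^s$ lift to loops of transformations of the $(y,z)$--space
which preserve $\alpha'+dz$. The lifts close up, because they are the identity for large
$|y|$. Compose them with the translation of $z$ by $\int_0^t(\bar b^s-b^s)$, which is also a
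loop, and let them act trivially on $u$. We obtain a homotopy $\psi^s$ of homogeneous loops
on the cone, with
\begin{equation}\label{eq-gain}
G_{\psi^s}=u\,\bigl(g^s_t(y)+\bar b^s-b^s(t)\bigr)>u\,\bar b^s\qquad\text{for }y\in X .
\end{equation}

\medskip
{\bf Step 3: the squeezing.} Choose $\eta\in(0,1)$ so small that $(1+\eta)L'<1$ and that
$X_0/\sqrt u\subset X$ whenever $|u-1|\le\eta$. The annulus $\{|u-1|<\eta\}\subset\C$ has
area $2\eta T$. For large $T$, a Hamiltonian isotopy of the plane therefore moves
$\mathcal D$ into this annulus. Lifting it to $V$, we may assume that our compact set lies in
$Y\times S^1$, where $Y=\{y\in X,\ |u-1|\le\eta\}$.

By \eqref{eq-gain}, $1+G_{\psi^s}>0$ on $Y\times S^1$ for all $s$. So by Lemma
\ref{lem-embed} the maps $\Phi_{\psi^s}$ form a contact isotopy near $Y\times S^1$. On any
bounded interval of $s$ it extends to a compactly supported contact isotopy of $V$. The sets
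$\psi^s_t(Y)$ are bounded uniformly in $s$ and $t$, since $u$ is preserved and all
$\lambda^s_t$ are supported in one compact set. Finally, $G_{\psi^s}\to+\infty$ uniformly on
$Y\times S^1$ as $s\to\infty$. Hence $\Phi_{\psi^s}(Y\times S^1)\subset\wh B(r)$ for large
$s$. \qed

\section{Discussion and further directions}\label{sec-disc}

\subsection{The room needed for squeezing}

Let $U=\{E<1\}$ be a smooth convex domain with $\ehz(U)=1$, and put
$A(R)=\{E<R\}\times S^1$. Combine Theorem \ref{thm-depth} with \cite[Theorem 1.19(ii)]{EKP}.
It follows that for $R<1$ the closure of $A(R)$ can be squeezed into $A(R)$ without leaving
$A(R')$, for any $R'>R/(1-R)$. For the ball and $R=1/k$, this amount of room is optimal by
\cite[Theorem 1.5]{EKP}. So no convex shape needs more room than this bound for the ball.

\subsection{Convex Reeb flows and semigroups}

Homotopy classes of positive paths on the sphere, with fixed end points and through positive
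paths, form a semigroup. It is studied in \cite[Section 6.3]{EKP}. Its ideal $\Gamma$
consists of the classes which absorb positive contractible loops, and the domains associated
with elements of $\Gamma$ are negligible.

Our results locate the moment at which a convex Reeb flow $\phi_E^t$ enters $\Gamma$. If
$T>c(E)$, choose $\Delta$ with $\mu_E(\Delta)<T$. Then the paths $\phi_E^{Tt}f_{t,s}$,
$t\in[0,1]$, are positive for all $s$. So the class of $\{\phi_E^{Tt}\}$ absorbs a positive
contractible loop, hence all its powers, and it lies in $\Gamma$. If $T<c(E)$, the associated
domain $D(TE)$ is not negligible, and the class does not lie in $\Gamma$.

\subsection{What remains open}

We have not determined $sq(U)$ for non-convex $U$. In particular, we do not know whether
$sq(U)\le e(U)$ always holds, that is, whether the extra plane in Theorem \ref{thm-energy} can
be removed.

Our method also gives no information above the threshold. If $U$ is convex and $\ehz(U)<k$ for
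an integer $k\ge2$, can $\wh U$ be squeezed into $\wh C(k)$? Theorem \ref{thm-convex} applies
on the $k$--fold cover of $V$, but the squeezing it provides does not commute with the deck
transformations. For large $k$ the question is a contact relative of the problem of whether
$\oc=\ehz$ on convex domains.

\end{document}
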